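\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\mphi}{\widetilde\varphi}
\newcommand{\Z}{\mathbb Z^2}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\n}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\connect}[1]{\overset{#1}\longleftrightarrow}
\DeclareMathOperator{\cp}{cap}
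\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\err}{err}

\begin{document}

\title{Exact one-arm asymptotics for the two-dimensional discrete Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the first-order asymptotics of the point-to-bulk one-arm probability for level sets of the discrete Gaussian free field (GFF) in a box of $\Z$. This probability was previously known up to constants. At every level $h$, its product with $\sqrt{\log N}$ converges to $\Theta(h-\kappa)$, where $\Theta$ is the corresponding limit for the metric-graph GFF and $\kappa>0$ is a constant of the lattice. We express $\Theta$ through the critical Brownian loop soup. The main step is a height gap theorem for nearest-neighbor clusters on $\Z$.
\end{abstract}

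\maketitle

\section{Introduction}

The level sets of the Gaussian free field (GFF) are a basic example of percolation with long-range correlations \cite{BLM}. The model has two versions. In the discrete one, a path is open if the field lies above a given level at its vertices. In the metric-graph one, due to Lupu \cite{Lupu}, the field is interpolated by Brownian bridges and must stay above the level along the edges too. Metric-graph clusters obey exact formulas \cite{LW,DW,DPR}, and in the plane their scaling limit is known \cite{LupuCLE,ALS,ALSexc}.

Less is known about discrete clusters in the plane. Crossings of annuli were studied in \cite{DL,DEPTV}, and two-sided level sets most recently in \cite{FX}. Ding, Wirth and Wu \cite{DWW} showed that the two versions have different crossing probabilities, and Aru, Lupu and Sep\'ulveda \cite{ALSexc} conjecture that their sign clusters have different scaling limits. Bi, Gao and Li \cite{BGL} proved that at any fixed level, in both versions, the origin is connected to $\partial B_{N/2}$ with probability of order $(\log N)^{-1/2}$. They also proved that the difference between the two probabilities has this order. For a massive metric-graph field, related estimates appear in \cite{RZ}.

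In this work we replace these bounds by limits and identify the relation between the two models: to first order, passing from the metric graph to the lattice lowers the level by a constant.

\subsection*{Notation}

We use the normalization of \cite{BGL}. All distances are in the $l^\infty$ norm $|\cdot|$. Set $B(x,r)=\{y\in\Z:|y-x|\le r\}$ and $B_r=B(0,r)$, and write $\partial$ and $\partial_i$ for the outer and inner vertex boundaries. The discrete GFF $\varphi=\varphi_N$ vanishes outside $B_N$, and its covariance $G_N$ is the Green's function of simple random walk killed on leaving $B_N$. Its metric-graph extension is $\mphi=\mphi_N$. The one-arm events are
\[
\cO^h_a=\{0\connect{\varphi_N\ge h}\partial B_{aN}\},\qquad \wt\cO^h_a=\{0\connect{\mphi_N\ge h}\partial B_{aN}\},\qquad a\in(0,1),\ h\in\R .
\]
Let $\cC=\cC^h$ be the nearest-neighbor cluster of $0$ in $\{\varphi\ge h\}\cap B_N$, and let $\wt\cC^h$ be the cluster of $0$ in $\{\mphi\ge h\}$. Both are empty if $\varphi_0<h$. Exploring $\cC$ reveals the set
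\[
A=A^h=\{0\}\cup\cC\cup\partial\cC .
\]
We write $x^+=\max(x,0)$ and $x^-=\max(-x,0)$.

\subsection*{Results}

Consider the Brownian loop soup of intensity $\frac12$ in $(-1,1)^2$. Let $\mu$ be the intensity measure of those outer boundaries of its clusters that surround $0$. The outermost of them is a ${\rm CLE}_4$ loop \cite{SW}. For a compact $K\subset(-1,1)^2$, let $\cp K$ be the infimum of $\frac14\int\|\nabla f\|_2^2$ over test functions $f$ in the square with $f\ge1$ on $K$. Define
\begin{equation}\label{eq:Theta}
\Theta_a(h)=h^-+\sqrt{\frac\pi2}\int e^{-\frac{h^2}2\cp\gamma}\,\one\{\gamma\not\subset[-a,a]^2\}\,\mu(d\gamma).
\end{equation}
We first record the metric-graph limit, which we deduce from the convergence of sign clusters in \cite{ALSexc}.

\begin{proposition}\label{prop:metric}
For all $a\in(0,1)$ and $h\in\R$,
\[
\lim_{N\to\infty}\sqrt{\log N}\;\P[\wt\cO_a^h]=\Theta_a(h)\in(0,\infty).
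\]
The function $\Theta$ is continuous in $(a,h)$ and strictly decreasing in $h$, and $\Theta_a(h)\to h^-$ as $a\uparrow1$.
\end{proposition}

Our main result concerns the discrete field.

\begin{theorem}\label{thm:main}
There is a constant $\kappa\in(0,\infty)$ such that for all $a\in(0,1)$ and $h\in\R$,
\[
\lim_{N\to\infty}\sqrt{\log N}\;\P\big[0\connect{\varphi_N\ge h}\partial B_{aN}\big]=\Theta_a(h-\kappa).
\]
\end{theorem}

For $a=\frac12$ and fixed $h$, this sharpens \cite[Theorem 1.3]{BGL}. It also shows that the difference bounded from below in \cite[Theorem 1.4]{BGL} is asymptotic to $(\Theta_{1/2}(h-\kappa)-\Theta_{1/2}(h))/\sqrt{\log N}$. As $a\uparrow1$, the limit tends to $(\kappa-h)^+$. So the transition that occurs at level $0$ on the metric graph occurs at level $\kappa$ on the lattice.

Theorem~\ref{thm:main} follows from Proposition~\ref{prop:metric} and a stronger statement: the two events agree on the same realization of the field.

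\begin{theorem}\label{thm:comparison}
With the same constant $\kappa$, for all $a\in(0,1)$ and $h\in\R$,
\[
\P\big[\cO^h_a\,\triangle\,\wt\cO^{h-\kappa}_a\big]=o\big((\log N)^{-1/2}\big).
\]
\end{theorem}

The constant $\kappa$ is the average amount by which the field falls below $h$ on the outer boundary of $\cC$, with respect to harmonic measure. To state this, let $H_A$ and $p_A$ be the functions that are harmonic in $B_N\setminus A$, vanish outside $B_N$, and equal $\varphi$ and $1$, respectively, on $A$. Let $\Ext_\delta$ be the set of vertices joined to $\partial B_N$ by a path staying at distance greater than $\delta N$ from $A$. For $b\in(0,1)$ put
\[
\cB_b=\cB^h_b=\{\varphi_0\ge h,\ A^h\subset B_{bN}\}.
\]

\begin{proposition}[Height gap]\label{prop:gap}
There is $\kappa\in(0,\infty)$ such that for all $h\in\R$, $b\in(0,1)$ and small $\delta>0$,
\[
\err_\delta:=\sup_{z\in\Ext_\delta}|H_A(z)-(h-\kappa)p_A(z)|
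\quad\text{satisfies}\quad
\E[\err_\delta;\cB_b]=o\big((\log N)^{-1/2}\big).
\]
\end{proposition}

The closest earlier result is the height gap lemma of Schramm and Sheffield \cite{SS} for chordal contour lines on the triangular lattice. The boundary of a nearest-neighbor cluster on $\Z$ is not a contour line for a fixed triangulation, and its two sides are not symmetric. We do not use their lemma. Our proof gives neither a closed formula for $\kappa$ nor a rate of convergence, and it does not cover the endpoint $a=1$.

\subsection*{Proof strategy}

As in \cite{SS}, we look at the field from the point $Z$ where a random walk from the boundary first hits $A$, and we hook up an inner configuration with an outer one. The hook-up is achieved here by Cameron--Martin shifts, and it rests on two estimates.

First, Russo's formula bounds the expected number of boxes at which two large clusters meet. The reason is that in two dimensions, raising the field by a constant in a box has bounded cost. Second, at each scale the law of the field around $Z$ is uniformly absolutely continuous with respect to a GFF. The proof goes to the first good scale, as in the separation arguments that began with \cite{Kesten}, and uses independence across scales in the manner of \cite{GM}.

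The harmonic average of a bounded function of the boundary values is a martingale along the walk, so it is almost constant over most ranges of scales. If it had two different typical values, we could graft a piece of boundary of one type onto a cluster of the other type. The martingale would then oscillate in every range of scales, which is impossible. This proves Proposition~\ref{prop:gap}.

Finally, we compare $A^h$ with $\wt\cC^{h-\kappa}$ through their capacities, using the exploration martingale of \cite{DW}.

\subsection*{Organization}

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:metric} proves Proposition~\ref{prop:metric}. Section~\ref{sec:discrete} proves Proposition~\ref{prop:gap} and then Theorems~\ref{thm:main} and~\ref{thm:comparison}.

\section{Preliminaries}\label{sec:prelim}

Constants $c,C$ may change from line to line. Unless called universal, they may depend on the fixed parameters $a,b,h$, but never on $N$ or on a length scale. We put $b^+=(1+b)/2$. Paths and circuits are nearest-neighbor, and on the metric graph they include their edges. We write $\cF_S$ for the $\sigma$-algebra generated by the field on $S$.

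\subsection{Basic results on random walks}

Let $X$ be simple random walk, with law $P^x$, killed on leaving $B_N$. Let $\tau_S$ be its hitting time of $S$. The Dirichlet form is
\[
\ip fg=\tfrac14\sum_{\{x,y\}:\,x\sim y}(f_x-f_y)(g_x-g_y),\qquad \|f\|^2=\ip ff .
\]
The excursion measure $\n$ is the sum over $x\in\partial B_N$ of the laws of the walk from $x$, restricted to paths whose first step enters $B_N$. For $S\subset B_N$ set
\[
p_S(x)=P^x[\tau_S<\infty],\qquad e_S(x)=\n[\tau_S<\infty,\,X_{\tau_S}=x],\qquad \cp S=\sum_xe_S(x)=\|p_S\|^2 .
\]
The same definitions apply to compact subsets of the metric graph. A set that meets $\partial B_N$ has infinite capacity.

We use Harnack's inequality, gradient estimates for harmonic functions, and the following facts; see \cite{LL}.

\begin{itemize}
\item[(W1)] (Beurling estimate.) There is $\beta>0$ with the following property. If a connected set crosses $B(x,R)\setminus B(x,r)$, then a walk started on either side crosses this annulus without hitting the set with probability at most $C(r/R)^\beta$.
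\item[(W2)] $\cp\{0\}=1/G$, where $G:=G_N(0,0)\sim\frac2\pi\log N$. Also $\cp B_r\asymp1/\log(N/r)$ for $r\le N/2$, and $\cp B_{bN}\le C$.
\item[(W3)] If two connected sets cross $B(x,R)\setminus B(x,r)$, the effective conductance between them is at least $c\log(R/r)-C$. Indeed, each square $\partial_iB(x,j)$ contains an arc of length at most $8j$ joining them. In particular, for large $N$ a connected set joining $0$ to $\partial_iB_{bN}$ has capacity at least $\omega(b)>0$, where $\omega(b)\to\infty$ as $b\uparrow1$.
\item[(W4)] Let $a<a'<1$. If $S$ lies within distance $aN+1$ of $0$ and $S'\supset S$ joins $0$ to $\partial B_{a'N}$, then $\cp S'\ge\cp S+c(a,a')$ for large $N$. Indeed, the excursions that avoid $S$ and make a circuit in $B_{a'N}\setminus B_{aN+1}$ have mass at least $c$.
\end{itemize}

\subsection{The Gaussian free field}

For $f$ vanishing outside $B_N$ and $H\ge0$, the Cameron--Martin formula reads
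\begin{equation}\label{eq:CM}
\E[H(\varphi+f)]=\E\big[H(\varphi)e^{\ip\varphi f-\|f\|^2/2}\big].
\end{equation}
It implies
\begin{equation}\label{eq:shift}
\E\big[H(\varphi+f);\,|\ip\varphi f|\le K\big]\le e^{K+\|f\|^2/2}\,\E[H(\varphi)].
\end{equation}
By the Markov property, a Dirichlet GFF on a box is, on any smaller box $B(x,R)$, the sum of a Dirichlet GFF and an independent harmonic function. If the two boxes have comparable sizes, the maximum modulus of the harmonic function on $B(x,3R/4)$ has Gaussian tails, uniformly in $R$.

Our reference law $\P_R$ is the law of $\varphi_{2R}$ restricted to $B_R$.

\begin{lemma}\label{lem:AC}
Let $\phi$ be a Dirichlet GFF on a box $D$ with $B_{2R}\subset D\subset B_{KR}$. Let $g$ be harmonic and bounded by $K$ on $B_{3R/2}$. For every $\eps>0$ there is $\eta=\eta(\eps,K)>0$ such that, for each event $\cE$ depending on the field in $B_R$, if one of $\P_R[\cE]$ and $\P[\phi+g\in\cE]$ is at most $\eta$, then the other is at most $\eps$.
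\end{lemma}

\begin{proof}
Write $\phi=\varphi_{2R}+\mathfrak h$ on $B_{2R}$, with $\mathfrak h$ the harmonic part. Multiply $g+\mathfrak h$ by a cutoff that equals $1$ on $B_R$ and vanishes outside $B_{5R/4}$. By gradient estimates, the Dirichlet norm of the product is tight, uniformly in $R$. Given $\mathfrak h$, apply \eqref{eq:shift} to this function and to its negative.
\end{proof}

The next lemma is a version of the entropic repulsion bounds in \cite{SS,DWW,BGL}.

\begin{lemma}\label{lem:pin}
Let $I^+,I^-\subset B_N$ be disjoint. Let $\P^*$ be the law of $\varphi$ given that $\varphi\ge h$ on $I^+$ and $\varphi<h$ on $I^-$. Let $x\sim y$ be vertices of $B_{bN}$ with $y\in I^+$. If $N\ge N_0(h,b)$, then
\[
\P^*[\varphi_x\le h-t]\le Ce^{-ct^2}\quad\text{for all }t\ge0.
\]
If moreover $x\in I^-$, then $\E^*[h-\varphi_x]\ge c$. The constants are universal.
\end{lemma}

\begin{proof}
A GFF conditioned to lie in a product of intervals is stochastically increasing in the endpoints of the intervals and in its boundary values; see \cite[Lemma 4.2]{DWW}. Let $\mathfrak a$ be the potential kernel and $\phi$ the Dirichlet GFF on $B_N\setminus\{y\}$, so that ${\rm Var}\,\phi_z\le2\mathfrak a(z-y)$. Put $\phi'=\phi-K\mathfrak a(\cdot-y)$. For a large universal $K$,
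\[
\P[\phi'_z\ge0\text{ for some }z\in B_N\setminus\{y\}]\le\sum_{z\ne0}e^{-K^2\mathfrak a(z)/4}\le\tfrac12 .
\]
For large $N$ we have $h+\phi'\le0$ on $\partial B_N$. Thus $\P^*$ dominates the law of $h+\phi'$ given that $\phi'<0$ on $B_N\setminus\{y\}$. This gives the tail bound.

Let $x\in I^-$. By the symmetric bound, all neighbors of $x$ have values at most $h+C$ with $\P^*$-probability at least $\frac12$. Given all other values, $\varphi_x$ is a Gaussian of variance $1$, centered at the average of its neighbors and conditioned to be below $h$. The second claim follows.
\end{proof}

\subsection{Exploration martingales}

Put $M_S=\sum_xe_S(x)\varphi_x=\ip\varphi{p_S}$. If $S$ is a stopping set with $0\in S\subset B_{bN}$, then $M_S=\E[M_{B_{bN}}\mid\cF_S]$, so that
\begin{equation}\label{eq:mart}
\E[M_S\mid\varphi_0]=\varphi_0/G.
\end{equation}
Apply \eqref{eq:CM} with $f=-\theta p_S$ for each possible value $S$ of $A$. This gives a formula for changing the level: for $H\ge0$,
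\begin{equation}\label{eq:level}
\E\big[H(A^{h+\theta},M_{A^{h+\theta}}-\theta\cp A^{h+\theta});\cB_b^{h+\theta}\big]
=\E\big[H(A^h,M_{A^h})\,e^{-\theta M_{A^h}-\frac{\theta^2}2\cp A^h};\cB_b^h\big].
\end{equation}

On the metric graph, the law of the capacity is explicit \cite{LW,DW,DPR}. For $q>0$ and $\ell\in\R$ let $\theta(q,\ell)=\sqrt{\ell^2+2q}-\ell$, so that $q=\theta\ell+\theta^2/2$.

\begin{lemma}\label{lem:laplace}
Pin $\mphi$ to a value $h\ge\ell$ on a set $S_0\subset B_N$. Let $S$ be the union of the clusters of $\{\mphi\ge\ell\}$ that meet $S_0$. Then, with $\theta=\theta(q,\ell)$,
\[
\E\big[e^{-q(\cp S-\cp S_0)}\big]=e^{-\theta(h-\ell)\cp S_0}.
\]
For the unpinned field,
\begin{equation}\label{eq:caplaw}
\E\big[1-e^{-q\cp\wt\cC^\ell}\big]=\P[\ell\le\varphi_0<\ell+\theta]\sim\frac{\theta}{2\sqrt{\log N}} .
\end{equation}
\end{lemma}

\begin{proof}
Explore $S$ by continuously growing sets $S_t$, as in \cite{DW}. Then $M_{S_t}$ is a continuous local martingale with quadratic variation $\cp S_t-\cp S_0$. The process $M_{S_t}-\ell\cp S_t$ is nonnegative, and the capacity stops growing exactly when it vanishes. So $\cp S-\cp S_0$ is the hitting time of $0$ by a Brownian motion with drift $-\ell$ started at $(h-\ell)\cp S_0$. This gives the first formula. For the second, take $S_0=\{0\}$ and integrate over $\varphi_0$.
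\end{proof}

\subsection{Isomorphism theorem and circuit estimates}

We use the following form of the isomorphism theorem, from \cite{Lupu} and \cite[Propositions 2.4 and 2.5]{ALS}.

\begin{lemma}\label{lem:iso}
Let $\wt\phi$ be the Dirichlet GFF on a subdomain $D$ of the metric graph, and let $t\in\R$. Take a loop soup of intensity $\frac12$ in $D$ and an independent Poisson cloud of boundary excursions, whose intensity is $t^2/2$ times the excursion measure of $D$. The sign clusters of $\wt\phi-t$ have the law of the clusters of their union. Clusters containing an excursion have the sign of $-t$, and the others have independent uniform signs.
\end{lemma}

The cloud misses a given compact set $S$ with probability $e^{-\frac{t^2}2\cp_DS}$, where $\cp_D$ is the capacity relative to $D$.

\begin{lemma}\label{lem:circuit}
Fix $\delta>0$. The constants below depend on $\delta$.
\begin{itemize}
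\item[(a)] Let $r<r'$ be integers with $r,r'-r\ge\delta N$ and $B(x,r')\subset B_{(1-\delta)N}$. With probability at least $1-e^{-ct^2}$, the annulus $B(x,r')\setminus B(x,r)$ contains a circuit around $B(x,r)$ on which $\mphi>-t$.
\item[(b)] For a loop soup of intensity $\frac12$ in any subdomain of the box, the expected number of clusters of diameter at least $\delta N$ that meet $B_{(1-\delta)N}$ is at most $C$.
\item[(c)] For $r<R\le N$, with probability at least $1-C(r/R)^c$ the annulus $B_R\setminus B_r$ contains a circuit around $B_r$ on which $\mphi\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), the excursions that contain such a circuit have mass at least $c$, and we apply Lemma~\ref{lem:iso}. For (c), a loop of the soup makes a circuit in a given dyadic annulus, while staying in it, with probability at least $c$. These events are independent for disjoint annuli.

For (b), it suffices to count the clusters that cross one annulus as in (a), for large $N$. By (a) and \eqref{eq:shift}, with probability at least $c$ the annulus contains both a positive and a negative circuit. So the soup in the full box has a crossing cluster with probability at most $1-c$. Now reveal the clusters of the vertices of $B(x,r)$ one at a time. After each step, the remaining loops form a soup in a subdomain. Hence the number of crossing clusters is dominated by a geometric random variable.
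\end{proof}

\subsection{Regular scales}

For an integer $s\ge1$, an \emph{$s$-box} is a box $Q=B(x,s)$ with $x\in s\Z$. We write $jQ=B(x,js)$. Let $Q_s(y)$ be the $s$-box whose center $x$ satisfies $y\in x+[-s/2,s/2)^2$. The function
\[
\chi_Q(z)=\min\{1,(3-|z-x|/s)^+\}
\]
equals $1$ on $2Q$, vanishes outside $3Q$, and satisfies $\|\chi_Q\|\asymp1$. A \emph{circuit around $Q$} is a circuit in $2Q\setminus Q$ that surrounds $Q$.

We call $Q$ \emph{$L$-regular at height $\mathfrak m$} if $|\ip\varphi{\chi_Q}|\le L$, there is a circuit around $Q$ on which $\varphi>\mathfrak m-L$, and there is one on which $\varphi<\mathfrak m+L$. We call $Q$ \emph{$L$-tame} if it is $L$-regular at some height. By Lemma~\ref{lem:circuit}(a) and symmetry, a box whose size and distance to the boundary are comparable to the size of the domain is $L$-regular at height $0$ with probability at least $1-Ce^{-cL^2}$. We also note:
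\begin{equation}\label{eq:window}
\begin{gathered}
\text{if $Q$ is $L$-regular at height $\mathfrak m$, and neither $\{\varphi\ge h\}$ nor $\{\varphi<h\}$}\\
\text{contains a circuit around $Q$, then $|\mathfrak m-h|\le L$.}
\end{gathered}
\end{equation}

Fix $y\in B_{bN}$ and $s\ge1$, and let $Q_k=Q_{99^ks}(y)$ for $k\ge0$. Then $8Q_{k-1}\subset Q_k$. Since $99$ is odd, $Q_k$ determines all the later boxes. Let $k_N$ be the last index with $8Q_k\subset B_N$. For $k\le k_N$, let $\phi_k$ be the Dirichlet part of $\varphi$ in $8Q_k$, extended by zero.

\begin{lemma}\label{lem:scales}
There are a constant $L_0=L_0(b)$, a random index $k^*\ge1$, and events $\mathcal G_k,\mathcal S_k$ such that
\[
\{k^*=k\}\subset\mathcal G_k\cap\mathcal S_k,\qquad \P[\mathcal S_k]\le99^{-8(k-1)}\qquad(k\ge1).
\]
For $k\le k_N$, the event $\mathcal S_k$ depends only on $\phi_{k-1}$, and $\mathcal G_k$ depends only on the field outside $8Q_{k-1}$. On $\mathcal G_k$ there is a height $\mathfrak m_k$, also determined by the field outside $8Q_{k-1}$, such that $Q_k$ is $L_0$-regular at height $\mathfrak m_k$ and $|\varphi-\phi_{k-1}-\mathfrak m_k|\le L_0$ on $6Q_{k-1}$.
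\end{lemma}

\begin{proof}
Set $\phi_{k_N+1}=\varphi$ and $\xi_k=\phi_k-\phi_{k-1}$ for $1\le k\le k_N+1$. These increments are independent. The function $\xi_k$ is harmonic in $8Q_{k-1}$ and equals $\phi_k$ outside it. For $k\le k_N$, since $\chi_{Q_k}$ is supported in $8Q_k$ and constant near $8Q_{k-1}$,
\[
\ip\varphi{\chi_{Q_k}}=\ip{\phi_k}{\chi_{Q_k}}=\ip{\xi_k}{\chi_{Q_k}}.
\]
Let $\Delta_k$ be the infimum of those $t$ such that $|\xi_k|\le t$ on $6Q_{k-1}$ and, if $k\le k_N$, the box $Q_k$ is $t$-regular at height $0$ for $\xi_k$. Put $\Delta_k=0$ for $k>k_N+1$. The $\Delta_k$ are independent and have uniform Gaussian tails.

Let $\mathcal G_k=\{\Delta_i\le2^{i-k}L\text{ for all }i\ge k\}$, and let $k^*$ be the first $k\ge1$ for which $\mathcal G_k$ occurs. On $\mathcal G_k$, gradient estimates bound the oscillation of $\varphi-\phi_k=\sum_{i>k}\xi_i$ on $3Q_k$ by $C\sum_{i>k}99^{k-i}2^{i-k}L\le CL$. So the last assertion holds with $\mathfrak m_k=(\varphi-\phi_k)(y)$ and $L_0=CL$.

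Put $l_i=\#\{j\ge0:\Delta_i>2^jL\}$ and $\mathcal S_k=\{l_1+\dots+l_{k-1}\ge k-1\}$. Suppose $k^*=k$. For each $1\le j<k$ there is $i\ge j$ with $\Delta_i>2^{i-j}L$, and $\mathcal G_k$ forces $i<k$. Hence $\mathcal S_k$ occurs. Finally, choose $L$ so large that $\E[(2\cdot99^8)^{l_i}]\le2$, and apply Markov's inequality.
\end{proof}

\section{The Metric-Graph Case}\label{sec:metric}

We need the following results of \cite[Theorems 1--3 and Section 3]{ALSexc}, stated in our normalization. The continuum GFF in $(-1,1)^2$ can be written as $\Phi=\sum_k\sigma_k\nu_k$. The $\nu_k$ are positive measures whose supports $C_k$, ordered by decreasing diameter, are the closed clusters of the Brownian loop soup of intensity $\frac12$. The diameters tend to $0$, and the $\sigma_k$ are uniform signs, independent of each other and of the measures. Given the outer boundary $\gamma_k$ of $C_k$, the measure $\nu_k$ is that of a first passage set inside $\gamma_k$. Its mean is the continuum height gap, which is $\sqrt{2\pi}$ here, times Lebesgue measure on the interior of $\gamma_k$. Finally, in a coupling where the rescaled fields $\mphi_N$ converge to $\Phi$, the $k$-th largest sign cluster and its sign converge in probability to $(C_k,\sigma_k)$, with the Hausdorff metric on the sets.

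\begin{proof}[Proof of Proposition~\ref{prop:metric}]
Define, for a sign cluster $S$ of $\mphi$,
\[
\Psi(S)=e^{-\frac{h^2}2\cp S}\,\one\{S\text{ meets }B_{aN/2}\text{ and }\partial B_{aN}\},\qquad Y_N=\sum_S\sgn(S)\Psi(S).
\]
The signs are independent given the clusters, so $\E[Y_N^2]\le C$ by Lemma~\ref{lem:circuit}(b). By Lemma~\ref{lem:iso}, for $h\ge0$,
\begin{equation}\label{eq:signs}
\P[\wt\cO_a^h]=\E[\Psi(\wt\cC^0)]=\tfrac12\E[Y_N\sgn\varphi_0].
\end{equation}
The same lemma shows that nonempty clusters of $0$ avoiding the boundary have the same distribution at levels $h$ and $-h$. Therefore $\P[\wt\cO_a^{-h}]=\P[\wt\cO_a^h]+\P[|\varphi_0|<h]$. The last term is asymptotic to $h/\sqrt{\log N}$, so it suffices to treat $h\ge0$.

\smallskip\noindent\emph{Step 1: smoothing.}
Let $r_j=2^{-j}aN$. Let $\mathcal U_j$ be the event that $B_{aN/2}\setminus B_{r_j+1}$ contains a circuit around the origin on which $\mphi\ne0$. Then $Y_N\one_{\mathcal U_j}$ is determined by the metric-graph field outside $B_{r_j}$, and $\P[\mathcal U_j^c]\le C2^{-cj}$. Given the field outside $B_{r_j}$, the variable $\varphi_0$ is Gaussian with some mean $m_j$, and $\|m_j\|_{L^4}\le C\sqrt j$. Its conditional variance is at least $cG$ if $r_j\ge\sqrt N$, and is asymptotic to $G$ if $j$ is fixed.

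Fix $J$ and decompose according to the first $j\ge J$ for which $\mathcal U_j$ occurs, stopping when $r_j<\sqrt N$. H\"older's inequality gives
\[
\Big|\sqrt{\pi G/2}\;\E[Y_N\sgn\varphi_0]-\E[Y_N\one_{\mathcal U_J}m_J]\Big|\le C\sum_{j>J}\sqrt j\,\P[\mathcal U_{j-1}^c]^{1/4}+o(1)\le C2^{-cJ}+o(1).
\]
Let $\rho_J$ be a smooth probability density, obtained by rescaling a fixed one, supported within distance $4^{-J}$ of $0$. Put $\varphi(\rho_J)=N^{-2}\sum_x\rho_J(x/N)\varphi_x$. Its $L^4$ norm is at most $C\sqrt J$. Its conditional mean given the field outside $B_{r_J}$ is within $C2^{-J}+o(1)$ of $m_J$ in $L^2$. Hence
\begin{equation}\label{eq:smooth}
\limsup_{N\to\infty}\Big|\sqrt{\pi G/2}\;\E[Y_N\sgn\varphi_0]-\E[Y_N\varphi(\rho_J)]\Big|\le C2^{-cJ}.
\end{equation}

\smallskip\noindent\emph{Step 2: the continuum limit.}
For each fixed $t\in(0,1)$, almost surely no $C_k$ has $\max_{C_k}|z|=t$ or $\min_{C_k}|z|=t$. To see this, enlarge the square by a factor $\lambda>1$. A given cluster is hit by none of the additional loops with positive probability. By scaling, an atom at $t$ would then produce an atom at $t/\lambda$ for every $\lambda>1$. But there are only countably many atoms.

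By (W1), capacities converge when rescaled connected sets converge to a nontrivial continuum inside the square. So $Y_N$ converges in probability to its continuum analogue $Y$. By uniform integrability, for large $J$,
\[
\E[Y_N\varphi(\rho_J)]\to\E[Y\Phi(\rho_J)]=\E\sum_k\Psi(C_k)\nu_k(\rho_J)
=\sqrt{2\pi}\;\E\sum_{k:\,\gamma_k\not\subset[-a,a]^2}e^{-\frac{h^2}2\cp\gamma_k}\int_{{\rm int}\,\gamma_k}\rho_J .
\]
Now let $J\to\infty$. The loops that surround $[-a/2,a/2]^2$ contribute a finite amount that does not depend on $J$. The loops that meet this square and leave $[-a,a]^2$ have finite expected number, by Lemma~\ref{lem:circuit}(b) and Fatou's lemma, so dominated convergence applies to them. With \eqref{eq:signs}, \eqref{eq:smooth} and $G\sim\frac2\pi\log N$, we obtain the limit \eqref{eq:Theta}.

\smallskip\noindent\emph{Step 3: properties of $\Theta$.}
With positive probability a Brownian loop surrounds $[-a,a]^2$, so $\Theta_a>0$. Continuity and the limit as $a\uparrow1$ follow by dominated convergence, since there are no atoms and the clusters do not touch the boundary. Strict monotonicity on $[0,\infty)$ is clear. For $0\le h<h'$, Lemma~\ref{lem:iso} and \eqref{eq:caplaw} give
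\[
\P[\wt\cO_a^h]-\P[\wt\cO_a^{h'}]\le\E\big[1-e^{-\frac12(h'^2-h^2)\cp\wt\cC^h}\big]=\P[h\le\varphi_0<h'].
\]
So $\Theta_a$ is $\frac12$-Lipschitz on $[0,\infty)$. Since $\Theta_a(-h)=h+\Theta_a(h)$ for $h\ge0$, it is strictly decreasing on $(-\infty,0]$ as well.
\end{proof}

\section{The Discrete Case}\label{sec:discrete}

We call a vertex \emph{open} if $\psi:=\varphi-h$ is nonnegative there, and \emph{closed} otherwise. A \emph{cluster of $D$} is a connected component of the open vertices of $D$.

\subsection{Counting crossing clusters}

In this subsection $h=0$ and $B(x,R)\subset B_{3N/4}$. Let $\mathcal N(x,R)$ be the number of clusters of the annulus $B(x,R)\setminus B(x,R/2)$ that cross it. For an $s$-box $Q$ with $s\le R/100$ and center in $B(x,R/8)$, let $n_Q=n_Q(x,R)$ be the number of clusters of $B(x,R)$ that meet both $Q$ and $\partial_iB(x,R)$.

\begin{lemma}\label{lem:russo}
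For each $L$ there is $C_L$ such that, for every $s\le R/100$, the sum over these $s$-boxes satisfies
\[
\sum_Q\E\big[(n_Q-1)^+;\,Q\text{ is $L$-tame}\big]\le C_L\,\E[\mathcal N(x,R)].
\]
\end{lemma}

\begin{proof}
Let $V$ be the number of clusters of $B(x,R)$ that contain a crossing of the annulus. Then $V\le\mathcal N(x,R)$. Raising the field in $B(x,R/2)$ can only merge such clusters, so it cannot increase $V$. For $f$ supported in $B(x,R/2)$, define
\[
I(f)=-\frac d{dt}\E[V(\varphi+tf)]\Big|_{t=0}=-\E[V\ip\varphi f].
\]
This is linear in $f$, and nonnegative if $f\ge0$. Choose $f_0\ge0$ supported in $B(x,R/2)$, equal to $1$ on $B(x,R/4)$, with $\|f_0\|\le C$. Then $\sum_Q\chi_Q\le Cf_0$. Moreover, $\ip\varphi{f_0}$ is independent of the field outside $B(x,R/2)$, and hence of $\mathcal N(x,R)$. Therefore
\begin{equation}\label{eq:influence}
\sum_QI(\chi_Q)\le CI(f_0)\le C\,\E[\mathcal N(x,R)].
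\end{equation}

Fix $Q$ and write $\varphi=t_0\chi_Q+\varphi^\perp$, where $t_0=\ip\varphi{\chi_Q}/\|\chi_Q\|^2$. Then $t_0$ is independent of $\varphi^\perp$ and has a Gaussian density $p$ with variance of order $1$. The function $v(t)=V(t\chi_Q+\varphi^\perp)$ is nonincreasing, and $I(\chi_Q)=\E\int p(t)\,|dv(t)|$.

Suppose $Q$ is $L$-tame and $n_Q\ge2$. There is no closed circuit around $Q$, and there is no open one, since it would join the $n_Q$ clusters. By \eqref{eq:window}, adding $2L\chi_Q$ creates an open circuit around $Q$. So $v(t_0)-v(t_0+2L)\ge n_Q-1$, and $|t_0|\le CL$. It follows that
\[
(n_Q-1)^+\one\{Q\text{ is $L$-tame}\}\le C_L\int p(t)\,|dv(t)|.
\]
Take expectations and use \eqref{eq:influence}.
\end{proof}

\begin{lemma}\label{lem:count}
There is a universal constant $C$ such that $\E[\mathcal N(x,R)]\le C$.
\end{lemma}

\begin{proof}
Fix $N$, and let $\mathcal N^*<\infty$ be the maximum of $\E[\mathcal N(x,R)]$ over all $B(x,R)\subset B_{3N/4}$. Let $\delta<10^{-3}$. If $R<1/\delta$, then $\mathcal N(x,R)\le C/\delta$. Otherwise let $k_1$ be the largest integer with $99^{k_1}\le\delta R$, and put $\mathcal Z=\{y:0.7R\le|y-x|\le0.8R\}$.

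For each $y\in\mathcal Z$, select the largest $L_0$-tame box among $Q_{99^k}(y)$, $0\le k\le k_1$. If there is none, select $Q_1(y)$. Write $s_Q$ for the radius of $Q$. A $99^k$-box is selected only if the $k_1-k$ boxes above it are not tame. By Lemma~\ref{lem:scales}, this has probability at most $2\cdot99^{-8(k_1-k)}$. Hence
\[
\E\sum_{Q\text{ selected}}s_Q\le C\sum_{k\le k_1}R^2\,99^{-k}\,99^{-8(k_1-k)}\le CR/\delta.
\]

Choose a bounded number of points $x_j\in\mathcal Z$ such that the center of every box that can be selected lies in some $B(x_j,R/80)$. For each such box $Q$, fix one such $j$ and put $n_Q=n_Q(x_j,R/10)$. The box $B(x_j,R/10)$ lies inside the annulus, so at most $n_Q$ of the crossing clusters meet $Q$. Each crossing cluster contains a path across $\mathcal Z$, so it meets selected boxes of total radius at least $cR$. Since $n_Q\le9$ when $s_Q=1$,
\[
cR\,\mathcal N(x,R)\le\sum_{Q\text{ selected}}s_Qn_Q\le9\sum_{Q\text{ selected}}s_Q+\sum_{k\le k_1}99^k\sum_{s_Q=99^k}(n_Q-1)^+\one\{Q\text{ is $L_0$-tame}\}.
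\]
By Lemma~\ref{lem:russo}, we conclude that $\mathcal N^*\le C/\delta+C\delta\mathcal N^*$. Choose $\delta$ small.
\end{proof}

\subsection{The field seen from harmonic measure}

Now let $h$ be arbitrary, and put $\cR_b^h=\{\varphi_0\ge h\}\setminus\cB_b^h$. We first bound the total weight of the clusters.

\begin{lemma}\label{lem:mass}
There is a universal $h_0$ such that, for $h\ge h_0$ and $b\in(0,1)$,
\[
\limsup_{N\to\infty}\sqrt{\log N}\;\P[\cR_b^h]\le1/\omega(b).
\]
Moreover, for every $h$ we have $\E[\cp A;\cB_b]\le C(\log N)^{-1/2}$.
\end{lemma}

\begin{proof}
Let $S$ be the set revealed by exploring the cluster of $0$ inside $B_{bN}$. Given this cluster, the field is conditioned as in Lemma~\ref{lem:pin}. So for $h\ge h_0$, on $\{\varphi_0\ge h\}$, each $\varphi_x$ with $x\in S$ has conditional mean at least $1$. By \eqref{eq:mart},
\[
\E[\cp S;\varphi_0\ge h]\le\E[M_S;\varphi_0\ge h]\le\E[\varphi_0^+]/G=(2\pi G)^{-1/2}.
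\]
On $\cR_b^h$ we have $\cp S\ge\omega(b)$, and on $\cB_b^h$ we have $S=A$. This proves both claims for $h\ge h_0$.

For $h<h_0$, use \eqref{eq:level} with $\theta=h_0-h$. On $\cB_b^h$ the measure $e_A$ is carried by closed vertices, so $M_A\le h\cp A$. Since $\cp A\le C$, the exponential factor in \eqref{eq:level} is at least $c$.
\end{proof}

Let $\Q=\Q_{N,h,b}$ be the measure $\sqrt{\log N}\;\P\otimes\n$ on pairs $(\varphi,X)$, restricted to $\cB_b\cap\{\tau_A<\infty\}$. By Lemma~\ref{lem:mass}, its total mass $|\Q|$ is bounded. Put
\[
Z=X_{\tau_A},\qquad T_r=\inf\{t:\dist(X_t,A)\le r\}.
\]
All length scales in this subsection and the next are fixed before $N\to\infty$. We use three simple facts.
\begin{itemize}
\item[(Q1)] $\Q[|Z|\le\sqrt N]\to0$, by (W2). We discard this event without further comment.
\item[(Q2)] On $\cB_b$ we have $\n[T_r<\infty=\tau_A]=o(1)\cp A$ uniformly, by recurrence.
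\item[(Q3)] $\Q[|X_{T_r}-Z|>mr]\le Cm^{-\beta}+o(1)$, by (W1).
\end{itemize}
An event $\cE$ for fields on $B_R$ \emph{occurs at $v$} if $\psi(v+\cdot)\in\cE$.

\begin{proposition}\label{prop:AC}
For every $\eps>0$ and integer $m\ge1$ there is $\eta>0$ with the following property. For every $s\ge1$, all $N\ge N_0(s,m,\eps)$, and every event $\cE$ for fields on $B_{ms}$ with $\P_{ms}[\cE]\le\eta$,
\[
\Q[\cE\text{ occurs at some }v\in s\Z\cap B(Z,ms)]\le\eps .
\]
\end{proposition}

\begin{proof}
Put $R=ms$. For $v\in s\Z\cap B_{b^+N}$ with $|v|\ge\sqrt N/2$, let $w_v=e_A(B(v,R))\one_{\cB_b}$. We must bound $\sqrt{\log N}\sum_v\E[w_v;\cE\text{ at }v]$. Apply Lemma~\ref{lem:scales} with $y=v$ and base scale $R$. The event $99^{k^*}R>\sqrt N/100$ has probability $O(N^{-4})$, so its total contribution is negligible.

Fix $k$ with $99^kR\le\sqrt N/100$. Suppose that $\mathcal G_k$ occurs and $w_v>0$. There is no closed circuit around $Q_k$, because $\cC$ enters $Q_k$. There is no open one either, because it would belong to $\cC$ and stop the walk. So by \eqref{eq:window}, the event $\mathcal G_k'=\mathcal G_k\cap\{|\mathfrak m_k-h|\le L_0\}$ occurs.

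Let $f=-2L_0\chi_{Q_k}$. The field $\varphi+f$ has a closed circuit around $Q_k$. Its cluster of $0$ is contained in $\cC$ and still reaches $4Q_k$. A walk that reaches $Q_k$ without hitting $A$ also avoids the new explored set. It then hits that set before leaving $10Q_k$ with probability at least $c$. Hence, on $\mathcal G_k$,
\[
w_v(\varphi)\le C\,W_{v,k}(\varphi+f)\one_{\mathcal G'_k},\qquad
W_{v,k}:=e_A(10Q_k)\,\one_{\cB_b}\one\{\text{there is a closed circuit around }Q_k\}.
\]
Because of the closed circuit, $W_{v,k}$ is determined by the field outside $Q_k$. So the right side of the inequality is determined by the field outside $8Q_{k-1}$.

Condition on this field. The event $\mathcal S_k$ has conditional probability at most $99^{-8(k-1)}$. On $\mathcal G_k'$, the harmonic function $\psi-\phi_{k-1}$ is bounded by $2L_0$ on $B(v,2R)$. By Lemma~\ref{lem:AC}, $\cE$ then occurs at $v$ with conditional probability at most some $\delta_k(\eta)$, where $\delta_k(\eta)\to0$ as $\eta\to0$, uniformly in $R$. Using \eqref{eq:shift} to remove $f$, we get
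\[
\E[w_v;\,k^*=k,\ \cE\text{ at }v]\le C\min\{99^{-8(k-1)},\delta_k(\eta)\}\,\E[W_{v,k}].
\]
Finally, $\sum_vW_{v,k}\le Cm^299^{2k}\cp A\,\one_{\cB_b}$. By Lemma~\ref{lem:mass}, the quantity to be bounded is at most
\[
o(1)+Cm^2\sum_{k\ge1}99^{2k}\min\{99^{-8(k-1)},\delta_k(\eta)\}.
\]
The series tends to $0$ with $\eta$.
\end{proof}

Let $U(x;r,R)$ be the event that at most one cluster of $B(x,R)$ meets both $B(x,r)$ and $\partial_iB(x,R)$. It is preserved when the inner box shrinks or the outer box grows.

\begin{lemma}\label{lem:unique}
For every $\eps>0$ there is $m$ such that, for all $s\ge1$ and all large $N$,
\[
\Q[U(Z;s,ms)\text{ fails}]\le\eps.
\]
\end{lemma}

\begin{proof}
Let $Q^*=Q_{2s}(Z)$, which contains $B(Z,s)$. By Proposition~\ref{prop:AC}, there is $L=L(\eps)$ such that $Q^*$ is $L$-tame except on a set of mass $\eps/5$.

Let $R$ be a multiple of $200s$. Call a $2s$-box $Q$ \emph{exceptional} if it is $L$-tame and $n_Q(x,R)\ge2$ for some $x\in(R/100)\Z$ within distance $R/8$ of its center. By Lemmas~\ref{lem:russo} and~\ref{lem:count}, under $\P_R$ the expected number of boxes with this property for $x=0$ is at most $C_L$. By Markov's inequality and Proposition~\ref{prop:AC}, there is $K$, independent of $R$ and $s$, such that at most $K$ exceptional boxes meet $B(Z,R/2)$, except on a set of mass $\eps/5$.

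By (Q3), choose $\delta>0$ so that $z=X_{T_{\delta R}}$ is within distance $R/4$ of $Z$, except on a set of mass $\eps/5$. Off these sets, at most $K$ exceptional boxes meet $B(z,R/4)$, and $Z$ lies in this ball. Given the field and $z$, the walk first hits $A$ in any given $2s$-box with probability at most $C(s/\delta R)^\beta$, by (W1). So for large $R/s$, the box $Q^*$ is tame and not exceptional, except on a set of mass $\eps$. In that case $U(Z;s,2R)$ holds.
\end{proof}

\subsection{The height gap: proof of Proposition~\ref{prop:gap}}

Fix a continuous function $F:\R\to[0,1]$. Define
\[
u(z)=E^z\big[F(\psi(X_{\tau_A}));\tau_A<\infty\big],\qquad g_r=u(X_{T_r}),\qquad
\Osc(r',r)=\max_{T_r\le t,t'\le T_{r'}}|u(X_t)-u(X_{t'})|.
\]
Given the field, $u(X_{t\wedge\tau_A})$ is a martingale with values in $[0,1]$.

We compare two systems, with measures $\Q=\Q_{N,h,b}$ and $\Q'=\Q_{N',h',b'}$. Constants may now also depend on $h'$ and $b'$. Write $\Q^+=\Q_{N,h,b^+}$.

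\begin{proposition}\label{prop:graft}
For every $\eps>0$ there are $m_0,\sigma_0$ and $\eta>0$ with the following property. Let $m\ge m_0$ and $\sigma\ge\sigma_0$ be integers, and let $N,N'$ be large enough, depending on $m$ and $\sigma$. If, for some $t$,
\[
\Q[g_{m\sigma}\le t]\ge\eps\qquad\text{and}\qquad\Q'[g_{100\sigma}\ge t+\eps]\ge\eps,
\]
then $\Q^+[\Osc(\sigma/10,m\sigma)\ge\eps/2]\ge\eta$.
\end{proposition}

\begin{proof}
We use the scales
\[
\sigma,\qquad s_1=100\sigma\ \ll\ n_1\ \ll\ n,\qquad s=100n\ \ll\ \rho\ \ll\ r=m\sigma .
\]
Up to $\rho$, each is an integer multiple of the previous one. The ratios are chosen from left to right and do not depend on $\sigma,t,N,N'$.

\smallskip\noindent\emph{Step 1: a local pattern with a high value.}
Let $\mathcal T$ be the following event for a field $\psi$ on $B_{2n}$. There are a vertex $w\in B_{s_1}$, a cluster $\cK$ of $B_{2n}$, and a path $\gamma$ in $B_{2n}$ from $w$ to $\partial_iB_{2n}$, such that:
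\begin{itemize}
\item[(i)] $\cK$ meets $B_{n_1}$ and $\partial_iB_{2n}$, and $U(0;n_1+1,n)$ holds;
\item[(ii)] $\dist(\gamma,\cK)\ge s_1$;
\item[(iii)] with $\overline\cK=\cK\cup\partial\cK$, we have $E^w\big[F(\psi(X_{\tau_{\overline\cK}}));\tau_{\overline\cK}<\tau_{\partial B_{n_1}}\big]\ge t+7\eps/8$.
\end{itemize}

Under $\Q'$, let $w=X_{T_{s_1}}$ and let $v$ be the center of $Q_{s_1}(w)$. Choose $n_1/s_1$ so large that a walk from $w$ leaves $B(v,n_1)$ before hitting $A$ with probability at most $\eps/8$. By (Q3) and Lemma~\ref{lem:unique}, we may choose $n_1/s_1$, and then $n/n_1$, so that $|v-Z|\le2n_1$ and $U(v;n_1+1,n)$ hold except on a set of mass $\eps/4$.

Suppose that these two properties hold and $g_{s_1}\ge t+\eps$. Let $\cK$ be the cluster of $B(v,2n)$ containing a vertex of $\cC$ nearest to $w$. Let $\gamma$ be the reversed walk from $w$, stopped at $\partial_iB(v,2n)$. By uniqueness, $A$ and $\overline\cK$ agree in $B(v,n_1)$. Hence $\mathcal T$ occurs at $v$. This happens with $\Q'$-mass at least $\eps/2$, so Proposition~\ref{prop:AC} gives
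\begin{equation}\label{eq:pattern}
\P_{2n}[\mathcal T]\ge\eta_1,
\end{equation}
where $\eta_1>0$ does not depend on $\sigma$ or $t$.

\smallskip\noindent\emph{Step 2: placing the pattern next to a cluster with a low value.}
Under $\Q$, let $y=X_{T_s}$. Choose $p\in\cC$ with $|p-y|\le s+1$, and let $v$ be a point of $n\Z$ nearest to $(y+p)/2$. These choices use only $\cC$ and $y$. We have
\[
B(v,10n)\subset B(y,62n)\cap B(p,62n).
\]
The first box on the right is at distance at least $38n$ from $A$. The second is at distance at least $38n$ from $X[0,T_s]$.

By Proposition~\ref{prop:AC} and (Q3), there is $K$ such that, except on a set of mass $\eps/2$, the harmonic extension of $\psi$ into $B(v,4n)$ is bounded by $K$ on $B(v,3n)$. For a fixed walk and a fixed value of $v$, the field inside $B(v,4n)$ affects neither $A$, nor $g_r$, nor this bound. So Lemma~\ref{lem:AC} and \eqref{eq:pattern} give
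\[
\Q[g_r\le t,\ \mathcal T\text{ occurs at }v]\ge c_1,
\]
with $c_1>0$ independent of $\rho$ and $r$.

Next choose $\rho/s$, using Lemma~\ref{lem:unique} and (Q3), and then choose $L$, using Proposition~\ref{prop:AC}. We can arrange that the following event $\mathcal H$ has mass at least $c_1/2$:
\begin{itemize}
\item $g_r\le t$, $|y|\ge\sqrt N/2$, and $\mathcal T$ occurs at $v$;
\item $U(y;2s,\rho)$ holds;
\item every $\sigma$-box with center in $B(y,3\rho)$ is $L$-regular at height $h$.
\end{itemize}
The event $\mathcal H$ depends only on $\varphi$ and $X[0,T_s]$.

\smallskip\noindent\emph{Step 3: grafting.}
On $\mathcal H$, let $w,\cK,\gamma$ be as in the pattern at $v$. Choose a path $\Gamma^+\subset B(p,62n)$ from a vertex of $\cK\cap\partial_iB(v,2n)$ to $p$. Choose a path $\Gamma^-\subset B(y,62n)$ from the outer endpoint of $\gamma$ to $y$. We require both to avoid $B(v,2n-1)$, and
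\[
\dist(\Gamma^-\cup\gamma,\ \Gamma^+\cup\cK)\ge s_1/2.
\]
This is possible by (ii). Both paths first leave $B(v,2n)$ perpendicularly, which preserves the distance $s_1$. They then turn inside $B(v,10n)\setminus B(v,3n)$ until they face the opposite directions of $p$ and $y$, and continue straight to these points. The set
\[
\mathcal W=\big(X[0,T_s]\cap B(y,2\rho)\big)\cup\Gamma^-\cup\gamma
\]
is then at distance at least $50\sigma$ from $A\cup\cK\cup\Gamma^+$. Define
\[
f=L\sum_{Q\in\mathcal P^+}\chi_Q-L\sum_{Q\in\mathcal P^-}\chi_Q,\qquad
\mathcal P^+=\{Q_\sigma(x):x\in\Gamma^+\},\quad\mathcal P^-=\{Q_\sigma(x):x\in\mathcal W\}.
\]
The two sums have disjoint supports. The first is supported in $B(y,2s-1)\setminus B(v,n)$, and the second vanishes on $A\cup\overline\cK$. Hats will denote objects defined from the field $\wh\varphi=\varphi+f$. By regularity, $\wh\varphi$ has an open circuit around each box of $\mathcal P^+$ and a closed circuit around each box of $\mathcal P^-$. We make four observations.

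(a) \emph{$\wh\cC\supset\cC\cup\cK$.} Both $\cC$ and $\cK$ remain open. Circuits around $\sigma$-boxes whose centers are neighbors in $\sigma\Z$ intersect. The circuits at the two ends of $\Gamma^+$ meet $\cC$ and $\cK$.

(b) \emph{$\wh\cC\setminus\cC\subset B(y,\rho)$.} Take a path in $\wh\cC$ from a vertex outside $B(y,\rho)$ to $0$. Up to its first visit to $B(y,2s)$, it is open for $\varphi$. If there is no such visit, the vertex is in $\cC$. If there is one, the vertex is in $\cC$ by $U(y;2s,\rho)$.

(c) \emph{$X[0,T_s]\cup\Gamma^-\cup\gamma$ is at distance at least $\sigma/3$ from $\wh A$.} For points of $\mathcal W$ this follows from the closed circuits. For the rest of the walk it follows from (b).

(d) \emph{$\wh A$ and $\overline\cK$ agree in $B(v,n_1)$, and $f=0$ on their common part.} A vertex of $\wh\cC\cap B(v,n_1+1)$ is joined to $\partial_iB(v,n)$ by a path in $B(v,n)$ that is open for $\wh\varphi$, hence for $\varphi$. By (i), the vertex lies in $\cK$. The converse is (a).

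By (d) and (iii), $\wh u(w)\ge t+7\eps/8$. Let $z=X_{T_r}$. By (b), a walk from $z$ that hits $A$ before $B(y,\rho+1)$ contributes equally to $u(z)$ and $\wh u(z)$. So (W1) gives
\[
\wh u(z)\le u(z)+C(\rho/r)^\beta\le t+\eps/8,
\]
provided $m_0$ is large enough.

\smallskip\noindent\emph{Step 4: counting.}
Continue the walk from $y$. By (c) and the gradient estimate, $\wh u\ge t+3\eps/4$ on $B(w,c\eps\sigma)$. Take $\sigma_0$ large in terms of $\eps$. With probability at least $c_2$, the walk stays within distance $\sigma/10$ of $\Gamma^-\cup\gamma$ until it enters this ball, and afterwards hits $\wh A$ in $B(v,3s)$. Here $c_2>0$ depends only on $\eps$ and $s/\sigma$, since the route can be covered by a bounded chain of boxes of size $\sigma/100$.

For such a walk, $\wh T_r\le T_r$ by (a), and $\wh T_{\sigma/10}$ comes after the visit to the ball by (c). Thus $\wh\Osc(\sigma/10,r)\ge\eps/2$. By (b), also $\wh A\subset B_{b^+N}$.

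Split $\mathcal H$ into events $\mathcal H_{v,f}$ according to the values of $v$ and $f$. For each $v$, the number of possible $f$ is bounded in terms of $\rho/\sigma$. The quantities $\|f\|$ and $|\ip\varphi f|$ are bounded in terms of $\rho/\sigma$ and $L$. So the strong Markov property at $T_s$ and \eqref{eq:shift} yield
\[
\Q[\mathcal H_{v,f}]\le C'\,\Q^+\big[\Osc(\sigma/10,r)\ge\eps/2,\ Z\in B(v,3s)\big],
\]
with $C'$ independent of $\sigma$ and $m$. Sum over $f$ and over $v\in n\Z$. Each point lies in a bounded number of the boxes $B(v,3s)$, and $\Q[\mathcal H]\ge c_1/2$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
We first pass from fluxes to pointwise bounds. Fix $r\ge0$ and $H\ge0$. On $\cB_b$, for small $\delta$ and large $N$,
\begin{equation}\label{eq:harnack}
\sup_{z\in\Ext_\delta}E^z[H(X_{T_r});T_r<\infty]\le C_\delta\,\n[H(X_{T_r});T_r<\infty].
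\end{equation}
Indeed, the function of $z$ on the left is nonnegative and harmonic at distance greater than $r$ from $A$. The flux on the right is its integral against $e_{B_{b^+N}}$. Every point of $\Ext_\delta\cap B_{b^+N}$ is joined to $\partial_iB_{b^+N}$ by a Harnack chain of length at most $C_\delta$. Outside $B_{b^+N}$ we use the maximum principle.

By Lemma~\ref{lem:pin}, applied given $\cC$,
\begin{equation}\label{eq:UI}
\Q[\psi_Z\le-t]\le Ce^{-ct^2}|\Q|,\qquad\int\psi_Z^-\,d\Q\ge c\,|\Q| .
\end{equation}
If $|\Q|\to0$ for all $h$ and $b$, then \eqref{eq:harnack} and \eqref{eq:UI} give the proposition for any $\kappa$. Otherwise, fix $h',b'$ and a sequence $N'\to\infty$ along which $|\Q'|\ge c$ and the law of $\psi_Z$ under $\Q'/|\Q'|$ converges weakly to a law $\varrho$. Set
\[
\kappa=\int x^-\,\varrho(dx),\qquad\kappa_F=\int F\,d\varrho .
\]
By \eqref{eq:UI}, $0<\kappa<\infty$.

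Now fix $h,b$ and $\eps>0$. Take $m,\sigma_0,\eta$ that work in Proposition~\ref{prop:graft} for both orders of the two systems. Let $\sigma_j=\sigma_0(10m)^j$ and $\Osc_j=\Osc(\sigma_j/10,m\sigma_j)$. These oscillations are taken over consecutive time intervals. By orthogonality of martingale increments, Doob's inequality, (Q2) and Lemma~\ref{lem:mass},
\[
\sum_{j\le J}\int\Osc_j^2\,d\Q^+\le C
\]
for every $J$ and all large $N$. The same holds for the second system. Choose $J$ large in terms of $\eps$ and $\eta$. For all large $N,N'$ there is then $j\le J$ such that $\{\Osc_j\ge\eps/2\}$ has mass less than $\min(\eta,\eps)$ under both $\Q^+$ and $(\Q')^+$.

Put $r=m\sigma_j$. If $\Q'[g_r\ge t+2\eps]\ge2\eps$, then $\Q'[g_{100\sigma_j}\ge t+\eps]\ge\eps$, and Proposition~\ref{prop:graft} forces $\Q[g_r\le t]<\eps$. So for every $t$,
\[
\Q[g_r\le t]\;\Q'[g_r\ge t+2\eps]\le C\eps ,
\]
and likewise with the two systems exchanged. Integrating over $t\in[0,1]$ gives $\iint|g_r-g_r'|\,d\Q\,d\Q'\le C\eps$, where $g'_r$ refers to the second system. By the martingale property and (Q2), the mean of $g'_r$ under $\Q'/|\Q'|$ is $\kappa_F+o(1)$. Jensen's inequality now shows that for every large $N$ there is $r\le m\sigma_J$ with
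\[
\int|g_r-\kappa_F|\,d\Q\le C\eps .
\]
Apply \eqref{eq:harnack} with $H=|u-\kappa_Fp_A|$, noting that $p_A(X_{T_r})=1-o(1)$. Since $\eps$ is arbitrary,
\begin{equation}\label{eq:LLN}
\sqrt{\log N}\;\E\Big[\sup_{\Ext_\delta}|u-\kappa_Fp_A|;\cB_b\Big]\to0 .
\end{equation}

On $\Ext_\delta$ we have $H_A(z)=hp_A(z)-E^z[\psi^-(X_{\tau_A});\tau_A<\infty]$. Use \eqref{eq:LLN} with $F(x)=\min(x^-,K)/K$. By \eqref{eq:harnack} with $r=0$ and \eqref{eq:UI}, the remainder $(\psi^--K)^+$ contributes at most $C_\delta e^{-cK^2}$. Since $K\kappa_F\to\kappa$ as $K\to\infty$, the proof is complete.
\end{proof}

\subsection{Comparison with the metric-graph case: proof of Theorems~\ref{thm:main} and~\ref{thm:comparison}}

Put $\ell=h-\kappa$. Integrating $H_A-\ell p_A$ against $e_{B_{b^+N}}$, we obtain from Proposition~\ref{prop:gap} that, for all $h$ and $b$,
\begin{equation}\label{eq:flux}
\E\big[|M_A-\ell\cp A|;\cB_b^h\big]=o\big((\log N)^{-1/2}\big).
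\end{equation}
This gives one half of the capacity law \eqref{eq:caplaw} for the discrete cluster.

\begin{lemma}\label{lem:cap}
There is $q_0=q_0(h)$ such that, for $q\ge q_0$,
\[
\limsup_{N\to\infty}\sqrt{\log N}\;\E\big[1-e^{-q\cp A}\big]\le\theta(q,\ell)/2 .
\]
\end{lemma}

\begin{proof}
Choose $q_0$ so that $\theta=\theta(q,\ell)$ satisfies $h+\theta\ge h_0$ for $q\ge q_0$. Let $\mathsf D=e^{-\theta M_A-\theta^2\cp A/2}$. Since $e^{-q\cp A}=\mathsf D\,e^{\theta(M_A-\ell\cp A)}$, we have
\[
1-e^{-q\cp A}\le1-\mathsf D+\theta\,\mathsf D\,|M_A-\ell\cp A| .
\]
By \eqref{eq:level} and by \eqref{eq:flux} at level $h+\theta$, the last term has expectation $o((\log N)^{-1/2})$ on $\cB_b^h$. Also $\E[\mathsf D;\cB_b^h]=\P[\cB_b^{h+\theta}]$. The event $\{\varphi_0<h\}$ contributes at most $q/G$. Therefore
\begin{align*}
\E\big[1-e^{-q\cp A}\big]&\le\P[\cR_b^h]+\P[\cB_b^h]-\P[\cB_b^{h+\theta}]+o\big((\log N)^{-1/2}\big)\\
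&=\P[h\le\varphi_0<h+\theta]+\P[\cR_b^{h+\theta}]+o\big((\log N)^{-1/2}\big).
\end{align*}
Apply Lemma~\ref{lem:mass} and let $b\uparrow1$.
\end{proof}

Taking $q=1/t$, we get for all small $t>0$ and large $N$ that
\begin{equation}\label{eq:small}
\P[\cp A>t]\le\frac C{\sqrt{t\log N}},\qquad\E[\cp A;\cp A\le t]\le C\sqrt{\frac t{\log N}},
\end{equation}
where $C$ depends only on $h$.

Fix $q\ge q_0$. We measure how far a random set $S'$ protrudes from a random set $S$ by
\[
\mathsf d_N(S,S')=\sqrt{\log N}\;\E\big[e^{-q\cp S}-e^{-q\cp(S\cup S')}\big].
\]

\begin{lemma}\label{lem:contain}
For $0<\eps<\kappa$, we have $\mathsf d_N(A^h,\wt\cC^{\ell+\eps})\to0$.
\end{lemma}

\begin{proof}
Write $\wt\cC=\wt\cC^{\ell+\eps}$. We split the expectation into three parts. The limits are taken in the order $N\to\infty$, $\delta'\to0$, $\delta\to0$, $t\to0$, $b\uparrow1$.

\emph{Large clusters.} On $\cR_b^h$ we have $\cp A\ge\omega(b)$. By \eqref{eq:small}, this event contributes at most $C(h)e^{-q\omega(b)}$ for $b$ close to $1$.

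\emph{Small clusters.} Suppose that $A\subset B_{bN}$ and $\cp A\le t$, and condition on $\cF_A$. The field is below $h$ on the vertices of $A$ that can be hit from outside. Raising these values to $h$ can only increase $\cp(A\cup\wt\cC)$. So Lemma~\ref{lem:laplace} gives
\[
\E\big[1-e^{-q(\cp(A\cup\wt\cC)-\cp A)}\,\big|\,\cF_A\big]\le\theta(q,\ell+\eps)\,\kappa\cp A .
\]
By \eqref{eq:small}, this part contributes $O(\sqrt t)$.

\emph{The remaining clusters.} The event $\cB_b\cap\{\cp A>t\}$ has probability $O_t((\log N)^{-1/2})$. On it, $A$ has diameter at least $c(t)N$ by (W2). By (W1), a walk started within distance $\delta N+1$ of $A$ hits $A$ with probability $1-O_{t,b}(\delta^\beta)$. So if $\wt\cC$ contains no vertex of $\Ext_\delta$, then $\cp(A\cup\wt\cC)-\cp A=O_{t,b}(\delta^\beta)$. It remains to bound the probability that $\wt\cC$ meets $\Ext_\delta$. By Proposition~\ref{prop:gap}, we may assume that $\err_{\delta'}\le\eps/4$.

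Take a path in $\wt\cC$ from $0$, stopped just before its first vertex in $\Ext_\delta$. Keep the part after its last visit within distance $\delta'N$ of $A$. The vertices of this part lie in $\Ext_{\delta'}\setminus\Ext_\delta$. There $p_A\ge1-O_{t,b}(\delta^\beta)$, and hence $H_A\le\ell+\eps/2$ if $\delta$ is small. Extend $H_A$ linearly along edges. Then $\wt\phi=\mphi-H_A$ is at least $\eps/2$ on the path.

Given $\cF_A$, the field $\wt\phi$ is a Dirichlet GFF in the complement $D$ of $A$ in the box. The path lies in a cluster of $\{\wt\phi>\eps/4\}$ that has diameter at least $\delta N/2$ and meets $B_{b^+N}$. By (W3), this cluster has $\cp_D$ at least $c\log(\delta/\delta')-C$. By Lemma~\ref{lem:iso}, it is a loop cluster missed by an independent excursion cloud of intensity $\eps^2/32$. By Lemma~\ref{lem:circuit}(b), the conditional probability that such a cluster exists is at most $C_{\delta,\eps}(\delta'/\delta)^{c\eps^2}$. This tends to $0$ with $\delta'$.
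\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:comparison}]
Let $0<\eps<\kappa$ and $\wt\cC=\wt\cC^{\ell+\eps}$. We have
\[
\mathsf d_N(\wt\cC,A)=\mathsf d_N(A,\wt\cC)+\sqrt{\log N}\,\Big(\E\big[1-e^{-q\cp A}\big]-\E\big[1-e^{-q\cp\wt\cC}\big]\Big).
\]
So Lemmas~\ref{lem:cap} and~\ref{lem:contain}, together with \eqref{eq:caplaw}, give
\begin{equation}\label{eq:reverse}
\limsup_{N\to\infty}\mathsf d_N(\wt\cC,A)\le\tfrac12\big(\theta(q,\ell)-\theta(q,\ell+\eps)\big)\le\eps .
\end{equation}
For small $\delta>0$,
\[
\cO_a^h\,\triangle\,\wt\cO_a^\ell\subset
\big(\cO_a^h\setminus\wt\cO_{a-\delta}^{\ell+\eps}\big)\cup
\big(\wt\cO_{a+\delta}^{\ell+\eps}\setminus\cO_a^h\big)\cup
\big(\wt\cO_{a-\delta}^\ell\setminus\wt\cO_{a+\delta}^{\ell+\eps}\big).
\]
By (W4), on the first event $e^{-q\cp\wt\cC}-e^{-q\cp(A\cup\wt\cC)}\ge c_\delta$. On the second event the same holds with $A$ and $\wt\cC$ exchanged. So \eqref{eq:reverse}, Lemma~\ref{lem:contain} and Proposition~\ref{prop:metric} yield
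\[
\limsup_{N\to\infty}\sqrt{\log N}\;\P\big[\cO_a^h\,\triangle\,\wt\cO_a^\ell\big]\le\frac\eps{c_\delta}+\Theta_{a-\delta}(\ell)-\Theta_{a+\delta}(\ell+\eps).
\]
Let $\eps\to0$ and then $\delta\to0$. By the continuity of $\Theta$, this proves Theorem~\ref{thm:comparison}. Theorem~\ref{thm:main} now follows from Proposition~\ref{prop:metric}.
\end{proof}

\end{document}
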